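\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A proof of Pe\l czy\'nski's conjecture on\\ quadratic Rademacher chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture attributed to Pe\l czy\'nski asserts that the $L^2$ norm of a
Rademacher chaos of order two is at most twice its $L^1$ norm. We prove this
inequality and determine all cases of equality. By the same method we show
that the triangle facets are the facets of the cut polytope nearest to its
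barycentre, as conjectured by Deza, Laurent and Poljak (1992).
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\eps_1,\ldots,\eps_n$ be independent uniform random signs. How small can
the first absolute moment of a quadratic polynomial in these signs be, once
its variance is fixed? By a \emph{form} we mean a random variable
\[
 F=c+\sum_{i<j}a_{ij}\eps_i\eps_j
\]
with real coefficients. Its mean is $c$, and its standard deviation is
$\sigma(F)=(\sum_{i<j}a_{ij}^2)^{1/2}$. The forms with $c=0$ are the
Rademacher chaoses of order two. The chaos
$F=(\eps_1+\eps_2)(\eps_3+\eps_4)$ vanishes with probability $3/4$ and equals
$\pm4$ otherwise, so $\E|F|=1$ and $\sigma(F)=2$. The following conjecture,
attributed to Pe\l czy\'nski, says that this is the worst case.
See~\cite{IT,MO} for background on the problem.

\begin{conjecture}[Pe\l czy\'nski]\label{conj:pel}
For every $n$ and all real numbers $a_{ij}$,
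\[
 \Big(\sum_{i<j}a_{ij}^2\Big)^{1/2}
 \le2\,\E\Big|\sum_{i<j}a_{ij}\eps_i\eps_j\Big|.
\]
\end{conjecture}

For linear sums the corresponding question goes back to Littlewood.
Szarek~\cite{Sz} showed that the best constant is $\sqrt2$, and
Haagerup~\cite{Haa} found the best constants for all moments. Lata\l a and
Oleszkiewicz~\cite{LO} gave a short spectral proof of Szarek's theorem that
works in every normed space. For later refinements, see~\cite{DDS,FW}. Two
applications of the linear inequality prove Conjecture~\ref{conj:pel} when
the pairs with $a_{ij}\ne0$ form a bipartite graph.

For general coefficients, the known bounds come from comparing moments.
H\"older's inequality and the fourth moment give the constant $\sqrt{15}$.
Bonami's hypercontractive inequality~\cite{Bon} gives
$\|P\|_2\le e^d\|P\|_1$ for polynomials of degree $d$; see
\cite[Chapter~9]{OD}. Eskenazis and Ivanisvili~\cite{EI} lowered the base to
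about $2.69$. For homogeneous polynomials, Ivanisvili and Tkocz~\cite{IT}
obtained $e^{d/2}$ from complex hypercontractivity. This gives
Conjecture~\ref{conj:pel} with $e$ in place of $2$, which is the best earlier
constant known to us.

Our main result settles Conjecture~\ref{conj:pel}. It allows an arbitrary
constant term and identifies the extremal forms.

\begin{theorem}\label{thm:main}
Every form satisfies $\E|F|\ge\sigma(F)/2$. A nonzero form attains equality
if and only if it is a multiple of $(\eps_i\pm\eps_j)(\eps_k\pm\eps_l)$ for
four distinct indices $i,j,k,l$.
\end{theorem}

For nonnegative forms, the same question is a problem of polyhedral
combinatorics. The cut polytope $\mathrm{CUT}_n$ is the convex hull of the
incidence vectors of the cuts of $K_n$, and its barycentre is
$(1/2,\ldots,1/2)$. Its \emph{triangle facets} are defined by
$y_{ij}+y_{ik}+y_{jk}\le2$ and $y_{ij}-y_{ik}-y_{jk}\le0$. Deza, Laurent and
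Poljak~\cite{DLP} conjectured that no facet is closer to the barycentre than
these. This was known for facets with coefficients in $\{0,\pm1\}$ and for
small $n$; see~\cite[Section~31.7]{DL}. We prove it in general.

\begin{theorem}\label{thm:cut}
Let $n\ge3$. Every supporting hyperplane of $\mathrm{CUT}_n$ has Euclidean
distance at least $1/(2\sqrt3)$ from the barycentre, with equality if and
only if it defines a triangle facet.
\end{theorem}

Section~\ref{sec:applications} contains two consequences of
Theorem~\ref{thm:main}. The first extends it to all polynomials of degree two
with coefficients in a Hilbert space. The second concerns a question of
Ben-Tal, Nemirovski and Roos~\cite{BNR} on the probability that a quadratic
form lies on a prescribed side of its mean. We raise the lower bound from
about $0.035$ to $(2-\sqrt3)/4>0.0669$.

\subsection*{Proof strategy}

Our proof resembles the scheme by which Fan and Chen~\cite{FC} proved the
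Manickam--Mikl\'os--Singhi conjecture. They apply spectral estimates to the
positive and negative parts of a random sum, compare first moments before and
after an exchange of two indices, and set the result against an explicit
fourth moment. Their comparison comes from the maximality of one weight.
Our exchange replaces $\eps_j$ by $\pm\eps_i$, and the comparison comes from
the extremality of the whole form.

Take $F$ minimizing $\E|F|$ subject to $\sigma(F)=1$. The spectral argument of
Lata\l a and Oleszkiewicz bounds the Fourier weight of $|F|$ on levels four
and higher. For a quadratic form it gives no upper bound on level two, and
this is the main obstacle. However, the coefficient of $|F|$ at
$\eps_i\eps_j$ is exactly the change in the first moment when $\eps_j$ is
replaced by $\eps_i$. The result of an exchange is again a form. By
extremality, the first moment cannot fall by a larger proportion than the
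standard deviation does. This bounds every coefficient on level two in terms
of the matrix $A=(a_{ij})$.

If some exchange makes $F$ constant, then $F-c$ factors and Szarek's theorem
finishes the proof. Otherwise we sum over all exchanges, and the total is
controlled by the fourth spectral moment $\tr A^4$. It follows that $A$ has a
dominant eigenvalue and that $|c|$ is small. Such a form resembles the
centred square of a linear sum, whose first absolute moment is too large.
We make this precise with a trigonometric test function and reach a
contradiction. For Theorem~\ref{thm:cut} we have $|F|=F$, and the sum over
exchanges is already enough.

\section{Controlling \texorpdfstring{$|F|$}{|F|} via spectral estimates and exchanges}
\label{sec:exchange}

Extend the coefficients of a form to a symmetric matrix $A$ with zero
diagonal. For $i\ne j$ put
\[
 r_i=\sum_k a_{ik}^2,\qquad b_{ij}=\sum_k a_{ik}a_{jk},\qquad
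 m_{ij}=|b_{ij}|+a_{ij}^2 .
\]
Thus $r_i$ and $b_{ij}$ are the entries of $A^2$, and
$\sum_i r_i=\tr A^2=2\sigma(F)^2$. The terms $k=i,j$ in $b_{ij}$ vanish, so
Cauchy--Schwarz gives
\begin{equation}\label{eq:m}
 m_{ij}\le\sum_{k\ne i,j}|a_{ik}||a_{jk}|+|a_{ij}||a_{ji}|\le\sqrt{r_ir_j}.
\end{equation}

For a function $G$ of the signs and $S\subseteq[n]$, write
$\widehat G(S)=\E[G\prod_{i\in S}\eps_i]$, and abbreviate
$\widehat G(\{i,j\})$ to $\widehat G_{ij}$. From now on $G=|F|$. The first
lemma is the argument of~\cite{LO} (see also~\cite{KLO}), with the second
level kept separate.

\begin{lemma}\label{lem:spectral}
Every form satisfies
\[
 \sigma(F)^2+2c^2\le2(\E G)^2+\sum_{i<j}\widehat G_{ij}^{\,2}.
\]
\end{lemma}
\begin{proof}
Let $G^{(i)}$ and $F^{(i)}$ be obtained by reversing $\eps_i$. Then
$|G-G^{(i)}|\le|F-F^{(i)}|$, and Parseval's identity gives
\[
 \sum_S|S|\widehat G(S)^2=\frac14\sum_i\E(G-G^{(i)})^2
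 \le\frac14\sum_i\E(F-F^{(i)})^2=2\sigma(F)^2 .
\]
Put $W=\sum_{i<j}\widehat G_{ij}^{\,2}$. Since $G$ is even, its coefficients
vanish on sets of odd size. The left-hand side is therefore at least
$2W+4(\E G^2-(\E G)^2-W)$. Substituting $\E G^2=\sigma(F)^2+c^2$ proves the
lemma.
\end{proof}

We shall use the linear inequality together with its equality case.

\begin{theorem}[Szarek, {\cite{Sz}}]\label{thm:szarek}
Let $L=\sum_k\ell_k\eps_k$ be nonzero, with real coefficients. Then
$\E|L|\ge(\frac12\sum_k\ell_k^2)^{1/2}$. Equality holds if and only if
exactly two coefficients are nonzero and they have the same absolute value.
\end{theorem}

If a uniform sign $\eps$ is independent of the pair $(X,Z)$, then
\begin{equation}\label{eq:sym}
 \E|X+\eps Z|=\E\max\{|X|,|Z|\}\ge\E|Z|.
\end{equation}
The coefficient of $\eps_i$ in $F$ is $\sum_k a_{ik}\eps_k$. Hence
Theorem~\ref{thm:szarek} gives
\begin{equation}\label{eq:row}
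 r_i\le2(\E|F|)^2\qquad(1\le i\le n).
\end{equation}

Now fix $i\ne j$ and $\eta\in\{-1,1\}$. Let $F_\eta$ be obtained from $F$ by
replacing $\eps_j$ with $\eta\eps_i$. We call this an \emph{exchange}. In the
theory of cut polyhedra, the case $\eta=1$ is known as
collapsing~\cite{DSDL}.

\begin{lemma}\label{lem:exchange}
The variable $F_\eta$ is a form with mean $c+\eta a_{ij}$, and
\begin{equation}\label{eq:exchange}
 \sigma(F_\eta)^2=\sigma(F)^2-a_{ij}^2+2\eta b_{ij},\qquad
 \E|F_\eta|=\E|F|+\eta\widehat G_{ij}.
\end{equation}
If $\eta b_{ij}\ge0$, then also $(\E|F_\eta|)^2\ge2|b_{ij}|$.
\end{lemma}
\begin{proof}
Write $F=c+a_{ij}\eps_i\eps_j+\eps_iL_i+\eps_jL_j+H$, where $L_i,L_j$ are
linear sums and $H$ is a chaos in the other $n-2$ signs. Then
\begin{equation}\label{eq:split}
 F_\eta=c+\eta a_{ij}+\eps_i(L_i+\eta L_j)+H .
\end{equation}
Since $\E L_iL_j=b_{ij}$, this gives the mean and the variance. The law of
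$F_\eta$ is that of $F$ conditioned on $\eps_i\eps_j=\eta$, so
$\E|F_\eta|=\E[G(1+\eta\eps_i\eps_j)]$. This is the second identity in
\eqref{eq:exchange}. Finally,
\[
 \E(L_i+\eta L_j)^2=\E(L_i-\eta L_j)^2+4\eta b_{ij}\ge4\eta b_{ij},
\]
and the last assertion follows from \eqref{eq:sym} and
Theorem~\ref{thm:szarek}.
\end{proof}

Fix $n\ge4$, and let $\kappa$ be the minimum of $\E|F|$ over forms in $n$
signs with $\sigma(F)=1$. The minimum exists by compactness, because
$\E|F|\ge|c|$. The example in the introduction shows that $\kappa\le1/2$.
We call $F$ \emph{extremal} if $\sigma(F)=1$ and $\E|F|=\kappa$. For such a
form, define
\begin{equation}\label{eq:delta}
 \delta_{ij}=1-\min_\eta\sigma(F_\eta)
 =1-\sqrt{1-a_{ij}^2-2|b_{ij}|}\in[0,1].
\end{equation}
This is the largest loss of standard deviation that an exchange at the pair
$i,j$ can cause. These losses must be large in total.

\begin{proposition}\label{prop:lower}
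If $F$ is extremal, then $|\widehat G_{ij}|\le\kappa\delta_{ij}$ for all
$i\ne j$, and
\begin{equation}\label{eq:lower}
 \sum_{i<j}\delta_{ij}^2\ge2+8c^2 .
\end{equation}
\end{proposition}
\begin{proof}
Regard $F_\eta$ as a form in $n$ signs. By homogeneity,
$\E|F_\eta|\ge\kappa\sigma(F_\eta)$. Thus \eqref{eq:exchange} gives
$\kappa+\eta\widehat G_{ij}\ge\kappa(1-\delta_{ij})$ for both values of
$\eta$, which is the first assertion. Lemma~\ref{lem:spectral} now yields
\[
 1+2c^2\le\kappa^2\Big(2+\sum_{i<j}\delta_{ij}^2\Big),
\]
and \eqref{eq:lower} follows from $\kappa\le1/2$.
\end{proof}

An individual loss, however, cannot be close to $1$ unless it equals $1$.

\begin{lemma}\label{lem:gap}
If $F$ is extremal and $\delta_{ij}<1$, then
\[
 4a_{ij}^2\ge(5\delta_{ij}-1)(1-\delta_{ij})
 \qquad\text{and}\qquad \delta_{ij}\le\frac59 .
\]
\end{lemma}
\begin{proof}
Omit the subscripts $ij$, and choose $\eta$ with $\eta b\ge0$. By
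Lemma~\ref{lem:exchange} and Proposition~\ref{prop:lower},
\[
 2|b|\le(\E|F_\eta|)^2\le\kappa^2(1+\delta)^2\le\frac{(1+\delta)^2}4 .
\]
By \eqref{eq:delta} we have $2|b|=2\delta-\delta^2-a^2$. Substitution gives
the first inequality.

Next, \eqref{eq:m} and \eqref{eq:row} give $|b|+a^2\le1/2$. Hence
$(1-\delta)^2=1-a^2-2|b|\ge a^2$, and so
$4(1-\delta)^2\ge(5\delta-1)(1-\delta)$. Dividing by $1-\delta$ gives
$\delta\le5/9$.
\end{proof}

\section{Moment inequalities for quadratic forms}\label{sec:moments}

We show that an extremal form has a pair with $\delta_{ij}=1$. If it had none,
we would obtain incompatible upper and lower bounds on $c$ in terms of the
spectral radius of $A$.

\subsection*{The fourth moment}

The next lemma is used for both theorems. The terms $a_{ij}^2m_{ij}$ account
for the diagonal of $A^2$, which a sum over pairs would otherwise omit.

\begin{lemma}\label{lem:sums}
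Every form satisfies
\begin{equation}\label{eq:sums}
 \sum_{i<j}\big(m_{ij}^2+a_{ij}^2m_{ij}\big)\le2\sigma(F)^4,\qquad
 \sum_{i<j}\big(b_{ij}^2+a_{ij}^2m_{ij}\big)\le\frac12\tr A^4 .
\end{equation}
\end{lemma}
\begin{proof}
Put $R=\sum_i r_i^2$. By \eqref{eq:m},
\[
 \sum_{i<j}a_{ij}^2m_{ij}\le\sum_{i<j}a_{ij}^2\,\frac{r_i+r_j}2=\frac R2,
 \qquad
 \sum_{i<j}m_{ij}^2\le\sum_{i<j}r_ir_j=2\sigma(F)^4-\frac R2 .
\]
Also $\tr A^4=R+2\sum_{i<j}b_{ij}^2$. Both bounds follow by addition.
\end{proof}

\begin{lemma}\label{lem:upper}
Suppose that $F$ is extremal and $\delta_{ij}<1$ for all $i\ne j$. Let
$\lambda$ be the spectral radius of $A$. Then $6/5<\lambda\le\sqrt2$ and
\begin{equation}\label{eq:upper}
 200c^2\le19(\lambda^2-1)^2-7 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:delta} and Lemma~\ref{lem:gap}, the elementary
Lemma~\ref{lem:pair} in the appendix applies to each pair, with
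$\alpha=a_{ij}^2$ and $\beta=|b_{ij}|$. It gives
\[
 \begin{aligned}
 25\delta_{ij}^2&\le31b_{ij}^2+55a_{ij}^2|b_{ij}|+43a_{ij}^4\\
 &=19\big(b_{ij}^2+a_{ij}^2m_{ij}\big)+12\big(m_{ij}^2+a_{ij}^2m_{ij}\big).
 \end{aligned}
\]
Sum over $i<j$. Using \eqref{eq:lower} on the left and \eqref{eq:sums} on the
right, we obtain
\begin{equation}\label{eq:trace}
 50+200c^2\le\frac{19}2\tr A^4+24 .
\end{equation}
In particular $\tr A^4>2$. Since $\tr A^2=2$, we have $\lambda^2\le2$ and
$\tr A^4\le2\lambda^2$, so $\lambda>1$. Separating one eigenvalue of modulus
$\lambda$ from the others gives
\[
 \tr A^4\le\lambda^4+(2-\lambda^2)^2=2+2(\lambda^2-1)^2 .
\]
Inserting this in \eqref{eq:trace} proves \eqref{eq:upper}. The right-hand
side of \eqref{eq:upper} is negative for $1\le\lambda\le6/5$, so
$\lambda>6/5$.
\end{proof}

\subsection*{A first-moment bound}

To bound $c$ from below, we test $F$ against a bounded function built from an
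eigenvector. The first test is the real part of a normalized Riesz product of
Salem--Zygmund type~\cite{SZ}. It is least effective when the eigenvector is
spread out. In that case its third harmonic is almost orthogonal to $F$, and
we can use that harmonic to lower the maximum of the test function.

\begin{lemma}\label{lem:test}
Suppose that $\sigma(F)=1$ and $\E|F|\le1/2$. Then every eigenvalue $\lambda$
of $A$ satisfies
\[
 c>\frac76\Big(\lambda-\frac65\Big).
\]
\end{lemma}
\begin{proof}
Suppose instead that $7\lambda/6-c\ge7/5$. Choose a real vector $v$ with
$Av=\lambda v$ and $\sum_k v_k^2=7/3$. Put
\[
 y_k=v_k^2,\qquad \theta_k=\arctan v_k,\qquad
 \Theta=\sum_k\theta_k\eps_k,\qquad D=\sum_k\frac{y_k^2}{1+y_k}.
\]
We have $e^{\mathrm i\Theta}=\prod_k(1+y_k)^{-1/2}(1+\mathrm i v_k\eps_k)$ and
$\sum_{j<k}a_{jk}v_jv_k=7\lambda/6$. Consequently
\[
 -\E[F\cos\Theta]=\Big(\frac{7\lambda}6-c\Big)\prod_k(1+y_k)^{-1/2}.
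\]
For $y\ge0$, differentiation shows that $\log(1+y)\le y-y^2/(2+2y)$. The
product is therefore at least $e^{-7/6+D/4}$. As $e^{7/6}<3.212$, we get
\begin{equation}\label{eq:first}
 -\E[F\cos\Theta]\ge0.435\,(1+D/4).
\end{equation}
The left-hand side is at most $\E|F|\le1/2$, so $D\le3/5$.

Now put $\Phi=e^{3\mathrm i\Theta}$ and
$p_k=\sin^2(3\theta_k)=y_k(3-y_k)^2/(1+y_k)^3$. The identity
\[
 \frac{y(3-y)^2}{(1+y)^3}-7y+\frac{16y^2}{1+y}
 =\frac{y(3y-1)^2(y+2)}{(1+y)^3}
\]
shows that $\sum_k p_k\ge49/3-16D$. Moreover,
$|\widehat\Phi(S)|^2=\prod_{k\in S}p_k\prod_{k\notin S}(1-p_k)$.
Cauchy--Schwarz with weights $4^{|S|}$ gives
\[
 |\E F\Phi|^2
 \le\sum_S4^{|S|}\widehat F(S)^2\sum_S4^{-|S|}|\widehat\Phi(S)|^2
 =(16+c^2)\prod_k\Big(1-\frac34p_k\Big).
\]
Since $|c|\le\E|F|\le1/2$ and $1-x\le e^{-x}$, it follows that
\begin{equation}\label{eq:third}
 \frac16\,\big|\E[F\cos3\Theta]\big|\le0.68\,e^{6D-49/8}.
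\end{equation}

For real $t$, the function
$\cos t-\frac16\cos3t=\frac32\cos t-\frac23\cos^3t$ has absolute value at
most $\sqrt3/2$. Hence \eqref{eq:first} and \eqref{eq:third} give
\[
 \frac{\sqrt3}4\ge-\E\Big[F\Big(\cos\Theta-\frac16\cos3\Theta\Big)\Big]
 \ge J(D):=0.435\Big(1+\frac D4\Big)-0.68\,e^{6D-49/8}.
\]
The function $J$ is concave. From $e^{49/8}>450$ and $e^{101/40}>12$ we get
$J(0)>0.4334$ and $J(3/5)>0.44$. Thus $J(D)>0.4334$, whereas
$\sqrt3/4<0.4331$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:degenerate}
Every extremal form has a pair $i\ne j$ with $\delta_{ij}=1$.
\end{proposition}
\begin{proof}
Suppose that all $\delta_{ij}$ are less than $1$. Replacing $F$ by $-F$
preserves extremality and every $\delta_{ij}$, so we may assume that the
spectral radius $\lambda$ is an eigenvalue of $A$. By Lemma~\ref{lem:upper}
we have $6/5<\lambda\le\sqrt2$. The lower bound in Lemma~\ref{lem:test} is
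then positive and may be squared. Together with \eqref{eq:upper}, it gives
\[
 272\Big(\lambda-\frac65\Big)^2<200c^2\le19(\lambda^2-1)^2-7 .
\]
Lemma~\ref{lem:quartic} shows that this is impossible.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:cut}}\label{sec:proofs}

\begin{proof}[\bfseries Proof of Theorem~\ref{thm:main}]
By adding unused signs we may assume $n\ge4$. Let $F$ be extremal. By
Proposition~\ref{prop:degenerate}, there are $i\ne j$ and $\eta$ with
$\sigma(F_\eta)=0$. In \eqref{eq:split} we then have $H=0$ and
$L_j=-\eta L_i$. Thus $1=a_{ij}^2+2\E L_i^2$, and so
\[
 r_i=a_{ij}^2+\E L_i^2=\frac{1+a_{ij}^2}2 .
\]
Since $r_i\le1/2$ by \eqref{eq:row}, we must have $a_{ij}=0$. Hence
\[
 F=c+(\eps_i-\eta\eps_j)L_i,\qquad \E L_i^2=\frac12 .
\]
Conditioning on $\eps_i\eps_j$ and using \eqref{eq:sym} and
Theorem~\ref{thm:szarek}, we obtain
\[
 \frac12\ge\kappa=\frac{|c|}2+\frac12\E|c+2\eps_iL_i|
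 \ge\frac{|c|}2+\E|L_i|\ge\frac{|c|}2+\frac12 .
\]
Therefore $\kappa=1/2$, and the inequality follows by homogeneity. The same
chain forces $c=0$ and equality in Theorem~\ref{thm:szarek}, so
$L_i=\pm\frac12(\eps_k\pm\eps_l)$ for two further indices $k,l$.

A nonzero form attaining equality has $\sigma(F)>0$, so it is a multiple of an
extremal form and has the stated shape. Conversely, each
$(\eps_i\pm\eps_j)(\eps_k\pm\eps_l)$ has first absolute moment $1$ and
standard deviation $2$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem~\ref{thm:cut}]
The cut vectors are given by $y_{ij}=(1-\eps_i\eps_j)/2$. Thus an inequality
$\sum_{i<j}a_{ij}y_{ij}\le a_0$ is valid for $\mathrm{CUT}_n$ exactly when the
form $F$ with coefficients $a_{ij}$ and mean $c=2a_0-\sum_{i<j}a_{ij}$ is
nonnegative. The distance from the barycentre to its hyperplane is
$c/(2\sigma(F))$. The triangle facets correspond to the forms
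\begin{equation}\label{eq:triangle}
 1+a_{ij}\eps_i\eps_j+a_{ik}\eps_i\eps_k+a_{jk}\eps_j\eps_k,
\end{equation}
where the three coefficients are signs with product $1$. We must show that a
nonnegative form with $c=1$ has $\sigma(F)^2\le3$, with equality only for
\eqref{eq:triangle}.

Any such form satisfies $|a_{ij}|=|\E F\eps_i\eps_j|\le\E F=1$. We may
therefore choose one for which $s=\sigma(F)^2$ is largest, and
\eqref{eq:triangle} shows that $s\ge3$. Fix $i\ne j$, and choose $\eta$ with
$\eta a_{ij}=-|a_{ij}|$. The form $F_\eta$ is nonnegative and has mean
$1-|a_{ij}|$. Maximality gives $\sigma(F_\eta)^2\le s(1-|a_{ij}|)^2$; this
also holds when the mean is zero, since then $F_\eta=0$. By
\eqref{eq:exchange},
\[
 s-a_{ij}^2-2|b_{ij}|\le s(1-|a_{ij}|)^2 .
\]
Equivalently,
\begin{equation}\label{eq:xi}
 m_{ij}\ge|a_{ij}|\,\xi_{ij},\qquad \xi_{ij}=s-\frac{s-1}2|a_{ij}| .
\end{equation}
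Since $s\ge3$ and $|a_{ij}|\le1$, we have $\xi_{ij}\ge(s+1)/2$, with equality
only if $|a_{ij}|=1$. Likewise $\xi_{ij}+|a_{ij}|\ge(s+3)/2$. The first bound
in \eqref{eq:sums} now gives
\[
 2s^2\ge\sum_{i<j}a_{ij}^2\,\xi_{ij}\big(\xi_{ij}+|a_{ij}|\big)
 \ge\frac{s(s+1)(s+3)}4 .
\]
Hence $(s-1)(s-3)\le0$, so $s=3$ and equality holds throughout.

It follows that every nonzero $a_{ij}$ is $\pm1$, and that exactly three
pairs have nonzero coefficients. For each of them \eqref{eq:xi} gives
$|b_{ij}|\ge1$, so the three pairs form a triangle. If the product of their
coefficients were $-1$, then $F$ would take the value $-2$. Thus every
maximizer has the shape \eqref{eq:triangle}.
\end{proof}

\section{Applications}\label{sec:applications}

Both corollaries follow from Theorem~\ref{thm:main} by standard arguments.

\begin{corollary}[Hilbert space coefficients]\label{cor:hilbert}
Let $P$ be a polynomial of degree at most two in $\eps_1,\ldots,\eps_n$ with
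coefficients in a real or complex Hilbert space. Then
\[
 \big(\E\|P-\E P\|^2\big)^{1/2}\le2\,\E\|P\| ,
\]
and the constant $2$ is best possible.
\end{corollary}
\begin{proof}
Replacing every $\eps_i$ by $\eps_0\eps_i$, where $\eps_0$ is a new sign,
preserves the law of $P$ and turns its linear terms into quadratic ones. So
let $P=u_0+\sum_{i<j}u_{ij}\eps_i\eps_j$. Regard the space as real, and let
$\gamma$ be a standard Gaussian vector in the span of the coefficients. Then
$\E_\gamma|\langle\gamma,u\rangle|=\sqrt{2/\pi}\,\|u\|$ on this span. Apply
Theorem~\ref{thm:main} to $\langle\gamma,P\rangle$, and then use Jensen's
inequality for the Euclidean norm:
\[
 2\sqrt{2/\pi}\;\E\|P\|
 \ge\E_\gamma\Big(\sum_{i<j}|\langle\gamma,u_{ij}\rangle|^2\Big)^{1/2}
 \ge\sqrt{2/\pi}\,\Big(\sum_{i<j}\|u_{ij}\|^2\Big)^{1/2}.
\]
The scalar case shows that the constant is sharp.
\end{proof}

\begin{corollary}[Deviation from the mean]\label{cor:sign}
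Let $B$ be a real symmetric $n\times n$ matrix, and let
$\eps=(\eps_1,\ldots,\eps_n)^{\mathsf T}$. Each of the events
$\{\eps^{\mathsf T}B\eps\le\tr B\}$ and $\{\eps^{\mathsf T}B\eps\ge\tr B\}$
has probability at least $(2-\sqrt3)/4$.
\end{corollary}
\begin{proof}
The form $F=\eps^{\mathsf T}B\eps-\tr B$ has mean zero. The claim is trivial
if $F=0$, so assume $\sigma(F)=1$. By Theorem~\ref{thm:main}, its positive and
negative parts satisfy $\E F_+=\E F_-\ge1/4$. Put $\mu=\Pr(F>0)$.
Cauchy--Schwarz gives
\[
 1=\E F_+^2+\E F_-^2\ge\frac1{16\mu}+\frac1{16(1-\mu)} .
\]
Thus $\mu(1-\mu)\ge1/16$, and both $\mu$ and $1-\mu$ are at least
$(2-\sqrt3)/4$.
\end{proof}

Ben-Tal, Nemirovski and Roos~\cite{BNR} proposed the value $1/4$ here, which
turned out to be too large~\cite{Yuan}. Lower bounds of $1/87$ and
$(2\sqrt3-3)/15$ were proved in~\cite{HLNZ} and~\cite{Ver}. When $B$ is the
Gram matrix of vectors $u_1,\ldots,u_n$, the two events compare
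$\|\sum_i\eps_iu_i\|^2$ with $\sum_i\|u_i\|^2$. This is the Hilbert space
version of Tomaszewski's problem, for which Dvo\v r\'ak and Klein~\cite{DK}
gave the bound $0.035$. We do not claim that the constant in
Corollary~\ref{cor:sign} is sharp.

\appendix
\section{Auxiliary estimates}\label{app:estimates}

We prove the two elementary inequalities used in Section~\ref{sec:moments}.

\begin{lemma}\label{lem:pair}
Let $0\le\delta\le5/9$ and $\alpha,\beta\ge0$. Suppose that
$\alpha+2\beta=2\delta-\delta^2$ and $4\alpha\ge(5\delta-1)(1-\delta)$. Then
\[
 25\delta^2\le31\beta^2+55\alpha\beta+43\alpha^2 .
\]
\end{lemma}
\begin{proof}
We may assume $\delta>0$. Put $u=2-\delta$ and $\tau=\alpha/\delta$, so that
$\beta=\delta(u-\tau)/2$. The claim becomes
\[
 Q(u,\tau):=31u^2+48u\tau+93\tau^2\ge100 .
\]
The function $Q$ is increasing in both nonnegative variables. If
$\delta\le1/5$, then $Q(u,\tau)\ge Q(9/5,0)=100.44$.

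If $1/5\le\delta\le1/2$, put $t=\delta-1/5$. Then
$\tau\ge5t(1-\delta)/(4\delta)\ge5t/4$, and
\[
 Q(u,\tau)\ge Q\Big(\frac95-t,\frac{5t}4\Big)\ge100.44-3.6t+116t^2>100 .
\]

Finally, let $1/2\le\delta\le5/9$. We have
$\tau\ge(6-5\delta-1/\delta)/4$. This expression decreases on the interval,
so $\tau\ge16/45$. Hence
$Q(u,\tau)\ge Q(13/9,16/45)=204703/2025>100$.
\end{proof}

\begin{lemma}\label{lem:quartic}
If $6/5\le\lambda\le\sqrt2$, then $19(\lambda^2-1)^2-7<272(\lambda-6/5)^2$.
\end{lemma}
\begin{proof}
Put $t=\lambda-6/5$, so that $0\le t\le0.22$. Then
\[
 (\lambda^2-1)^2=0.1936+2.112t+(6.64+4.8t+t^2)t^2
 \le0.1936+2.112t+7.75t^2 .
\]
It follows that
\[
 272t^2-19(\lambda^2-1)^2+7\ge124t^2-40.2t+3.32 .
\]
The last quadratic is positive, since its discriminant is
$1616.04-1646.72<0$.
\end{proof}

\section*{Statement on AI use}

This paper was written by Claude (Anthropic). No step of the proofs relies on
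a computer calculation.

\end{document}
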